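\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Kh}{\mathit{Kh}}
\newcommand{\rKh}{\widetilde{\mathit{Kh}}}
\newcommand{\HF}{\widehat{\mathit{HF}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}

\title{Exotic orientable surfaces in the four-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every sufficiently large $g$, we construct two closed, connected, oriented surfaces of genus $g$ in $S^4$ that are topologically isotopic but not smoothly equivalent. One of them has an unknotted torus as a smooth connected summand and the other does not. The obstruction comes from cobordism maps on the Heegaard Floer homology of branched double covers, applied inside a branched cover of infinite degree. With the mod $2$ reduction of odd Khovanov homology in place of Floer homology, the construction gives exotic oriented surface links in $S^4$ without gauge theory or holomorphic curves.
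\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Khovanov homologies and surfaces}
Khovanov homology \cite{Kh} assigns a linear map to each link cobordism \cite{BN}. So does the Heegaard Floer homology of the branched double cover, and Ozsv\'ath and Szab\'o \cite{OSdouble} joined the two theories by a spectral sequence. The search for an integral form of this spectral sequence led to odd Khovanov homology \cite{ORS}; see \cite{QY} for the integral spectral sequence in monopole Floer homology. Sarkar, Scaduto and Stoffregen \cite{SSS} lifted the odd theory and its cobordism maps to stable homotopy, and deduced bounds on the genus of surfaces in the four-ball. A main purpose of all these constructions is to understand smooth surfaces in dimension four.

Two smooth surfaces form an \emph{exotic pair} if they are ambiently isotopic through homeomorphisms, but no diffeomorphism carries one to the other. Exotic surfaces with boundary have been found using link Floer homology \cite{JMZ}, branched double covers \cite{Hay}, and Khovanov homology \cite{HS}. Khovanov homology also detects exotic four-manifolds with boundary \cite{RW}.

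Closed surfaces in $S^4$ have been harder. The Khovanov invariant of a closed oriented surface depends only on the genera of its components \cite{Ras,Tan,GL}. The odd invariant of a $2$-knot is more interesting, but it is determined by the homology of the branched double cover \cite{SVZ}. Exotic non-orientable surfaces in $S^4$ were found by Finashin, Kreck and Viro \cite{FKV}, and exotic projective planes by Miyazawa \cite{Miy}. It is a long-standing question whether orientable examples exist, and we know of no earlier example, connected or not.

\subsection{Exotic surfaces}
Call a surface \emph{stabilized} if some smoothly embedded four-ball meets it in a standard once-punctured torus. Equivalently, it is a smooth connected sum with an unknotted torus.

\begin{thm}\label{thm:main}
For every sufficiently large $g$ there are smooth, closed, connected, oriented surfaces $F,F^\star\subset S^4$ of genus $g$ that are topologically isotopic, such that $F^\star$ is stabilized and $F$ is not. In particular, $F$ and $F^\star$ form an exotic pair.
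\end{thm}

The proof uses Heegaard Floer homology. If several components are allowed, then Khovanov homology suffices. We work over $\FF_2$, where the even and odd theories agree.

\begin{thm}\label{thm:links}
There is an exotic pair of closed oriented surface links in $S^4$ that is distinguished by means of the cobordism maps on mod $2$ Khovanov homology.
\end{thm}

The surfaces have complicated fundamental groups, and we make no attempt to estimate their genus. The method does not produce exotic $2$-knots.

\subsection{Essential cobordisms and branched covers}
Both theorems start from a pair of surfaces with boundary.

\begin{thm}\label{thm:cob}
There are a knot $L$, connected oriented cobordisms $E,E^\star$ from $L$ to itself, and a four-ball $\BB$ in the interior of $I\times S^3$, with the following properties.
\begin{enumerate}[leftmargin=*]
\item $E\cap\BB$ is connected, with connected boundary, and $E^\star\cap\BB$ is stabilized.
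\item $E$ and $E^\star$ are related by a topological isotopy supported in $\BB$.
\item $E$ induces non-zero maps on reduced Khovanov homology and on the Heegaard Floer homology of the branched double cover.
\end{enumerate}
\end{thm}

Placing $E$ inside a closed surface does not help directly, since the invariants of the closed surface vanish. We arrange instead that $E$ is visible in a non-compact cover. Given an oriented four-manifold $W$, call an oriented four-manifold \emph{$W$-small} if each of its compact subsets embeds, preserving orientation, in a connected sum of finitely many copies of $W$.

\begin{thm}\label{thm:close}
Let $E$ be a connected oriented cobordism from a knot to itself, with branched double cover $W$. Let $\BB$ be an interior four-ball meeting $E$ in a connected surface with connected boundary. For every sufficiently large $g$ there are a closed, connected, oriented surface $F\subset S^4$ of genus $g$ containing a copy of $(\BB,E\cap\BB)$, and a cover $X\to S^4$ branched along $F$, such that a meridian of $F$ acts on the sheets with order exactly two and $X$ is $W$-small.
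\end{thm}

If $F$ were stabilized, then $X$ would have an $S^2\times S^2$ summand, and Floer homology forbids this.

The difficulty in Theorem~\ref{thm:close} is that a cover repeats $E$ infinitely often, while high powers of $E$ induce the zero map. So each copy of $E$ must lie on its own infinite line of product cobordisms. We build a surface that can be read in two ways, with $E$ lying on either of two lines, and we let the cover choose between the two readings as it grows along a tree.

In \S\ref{sec:maps} we collect what we need about surfaces and cobordism maps. In \S\ref{sec:ess} we prove Theorem~\ref{thm:cob}. In \S\ref{sec:pipe} we construct the closed surface, and in \S\ref{sec:exotic} we construct its cover and prove the remaining theorems. Three earlier ideas influenced the argument. The threading construction of \S\ref{sec:ess} is modelled on the way Akbulut and Yasui \cite{AY} make handlebodies Stein. Double points of branch surfaces were removed by piping in work of Iori and Piergallini \cite{IP}. Exotic closed manifolds were detected in infinite covers by Davis, Hayden, Huang, Ruberman and Sunukjian \cite{DHHRS}.

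\section{Cobordism maps}\label{sec:maps}

\subsection{Surfaces}
Everything is smooth unless stated otherwise. We write $U$ for the unknot and $-L$ for the mirror of $L$ with reversed orientation. Links are based, and a cobordism in $I\times S^3$ is a product near a base arc $I\times\{*\}$. Deleting a neighborhood of this arc turns a cobordism from $L_0$ to $L_1$ into a surface in $B^4$ bounded by $-L_0\#L_1$. We write $E\natural E'$ for the sum of two cobordisms along their base arcs. A Seifert surface, pushed into $B^4$, is regarded as a cobordism from $U$.

The \emph{group} of a surface is the fundamental group of its complement. A \emph{tube} is an oriented one-handle added along an arc whose interior misses the surface. Half twists in a band are signed so that the positive Hopf band has two negative half twists. We use three results.

\begin{enumerate}[leftmargin=*,label=(T\arabic*)]
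\item\label{T1} Two connected oriented surfaces with the same boundary, in the complement of finitely many open balls in $S^4$, become isotopic rel boundary after tubes are added to each \cite{BS}.
\item\label{T2} If a connected oriented surface has cyclic group, then adding a tube is the same as taking a connected sum with an unknotted torus \cite{Boy}. The group remains cyclic.
\item\label{T3} A knot with Alexander polynomial one bounds a locally flat disk in $B^4$ with group $\ZZ$ \cite[11.7B]{FQ}. Any two locally flat connected oriented surfaces that it bounds, with group $\ZZ$ and the same genus $n\geq3$, are topologically isotopic rel boundary \cite{CP}.
\end{enumerate}

\subsection{Two homology theories}
Let $H(L)$ be either of the $\FF_2$-vector spaces
\[
\HF(\Sigma(L))\qquad\text{and}\qquad \rKh_o(-L;\FF_2)=\rKh(-L;\FF_2),
\]
where $\Sigma(L)$ is the branched double cover. A cobordism $E$, orientable or not, induces a map $H(E)$. In the first case it is the map of the branched double cover, with the lift of the base arc as its path, summed over spin$^c$ structures \cite{OSfour,Zem}. For the second case see \cite{BN,LS}. Both theories have the following properties.

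\begin{enumerate}[leftmargin=*,label=(H\arabic*)]
\item\label{H1} $H$ is functorial, $H(E\natural E')=H(E)\otimes H(E')$, and turning a cobordism from $L_0$ to $L_1$ into one from $-L_1$ to $-L_0$ dualizes its map.
\item\label{H2} Fix a band on a link $J_\infty$, and let $J_n$ be the result of attaching it with $n$ extra negative half twists. There is an exact triangle
\[
H(J_\infty)\to H(J_n)\to H(J_{n-1})\to H(J_\infty).
\]
The first map is induced by the band, and the second by the saddle that removes a half twist \cite{Kh,OSdouble}.
\item\label{H3} If $L$ is a connected sum of non-split two-bridge links, then $\dim H(L)=\det L$ \cite{OSdouble}.
\item\label{H4} A ribbon concordance induces an injective map \cite{DLVW,LZ}.
\end{enumerate}

Suppose the three links in \ref{H2} are as in \ref{H3} and $\det J_n=\det J_\infty+\det J_{n-1}$. Then the first map of the triangle is injective and the second is surjective. We call such a triangle \emph{additive}.

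\begin{lem}\label{lem:positive}
Let $S$ be a connected strongly quasipositive Seifert surface, pushed into $B^4$. Attach disjoint oriented bands to $\partial S$ along prescribed arcs. If each band is given sufficiently many negative full twists, the resulting surface $S'$ has $H(S')\neq0$ in both theories.
\end{lem}

\begin{proof}
The branched double cover of $S$ is Stein \cite{LP}. Each band adds a two-handle, whose framing drops by one with each negative half twist. For sufficiently negative framings the handles can be attached along Legendrian knots with framing $tb-1$, so the cover of $S'$ is Stein. The dual of the map of a Stein filling sends the contact class to the generator of $\HF(S^3)$ \cite{OScontact,Pla04}.

For Khovanov homology, $\partial S$ has a Legendrian representative with $tb-\mathit{rot}=-\chi(S)$. Realize the cores of the bands by Legendrian arcs. Attaching an oriented Legendrian band raises $tb$ by one and preserves $\mathit{rot}$, and stabilizing its core adds a negative full twist. So $\partial S'$ has a transverse representative with $sl=-\chi(S')$. Its Plamenevskaya class $\psi$ \cite{Pla06} lies in the reduced complex. It is the leading term, in filtration level $sl$, of a canonical generator of the Bar-Natan deformation \cite{LNS}. Regard $S'$ as a connected cobordism from $\partial S'$ to $U$. Its map sends canonical generators to canonical generators, and sends level $sl$ to level $sl+\chi(S')-1=-1$. This is the level of the canonical generators of $U$, so $\psi$ has non-zero image. The map just considered is the dual of $H(S')$.
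\end{proof}

\subsection{The obstruction}

\begin{lem}\label{lem:obstruct}
Let $E$ be a connected oriented cobordism between knots, with branched double cover $W$, and let $k\geq1$.
\begin{enumerate}[leftmargin=*]
\item If $H(E)\neq0$ in Floer homology, then a punctured $S^2\times S^2$ does not embed in $\#^kW$.
\item If $H(E)\neq0$ in Khovanov homology, then the connected sum of $k$ copies of the pair $(I\times S^3,E)$, taken at interior points of $E$, is not stabilized.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The branched double cover $W'$ of $E\natural\cdots\natural E$ is obtained from $\#^kW$ by deleting neighborhoods of arcs joining boundary components. A punctured $S^2\times S^2$ is a regular neighborhood of a two-complex, so it can be moved off these arcs and off the base path. Then $W'$ has an $S^2\times S^2$ summand. Its map therefore factors through the addition of a $0$-framed unknot followed by a $0$-framed meridian, and this composite is zero. But the map is $H(E)^{\otimes k}\neq0$.

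(2) Delete neighborhoods of arcs that join boundary components and miss the surface. For the obvious arcs, the result is a cobordism in $I\times S^3$ consisting of $k$ split copies of $E$ joined by $k-1$ tubes. If the surface is stabilized, the ball exhibiting this can be shrunk towards a two-complex, and so assumed to miss the arcs. A standard handle multiplies the map on unreduced Khovanov homology by $2x=0$, where $x$ is the dot operator. So the map is zero.

On the other hand, by neck-cutting, a tube joining the $i$th and $j$th copies contributes the factor $x_i+x_j$. The tubes form a tree and $x_i^2=0$, so the map multiplied by $x_1$ is the tensor product of the $k$ dotted maps of $E$. Over $\FF_2$ the image of $x$ on unreduced homology is the reduced homology \cite{Shu}. So the dotted map of $E$ is non-zero, which is a contradiction.
\end{proof}

\section{Essential cobordisms}\label{sec:ess}

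\begin{defn}
A connected oriented cobordism between knots is \emph{essential} if it induces a non-zero map in both theories.
\end{defn}

A composite of essential cobordisms need not be essential, but a sum under $\natural$ is.

\subsection{Threading}
Let $S$ be a Seifert surface for a knot $J$, drawn as a disk with bands, with the base point on the boundary of the disk. A \emph{leg} $[k]$ on a band is an unknotted band with $k$ negative half twists, plumbed across it. A leg $[2,2]$ is a leg $[2]$ which itself carries a leg $[2]$.

The two edges of a band form a trivial tangle. In Conway's notation, with a negative half twist counted as $-1$, the legs $[3]$ and $[2,2]$ insert the rational tangles $\frac13$ and $\frac23$. So inserting these two legs and one negative half twist inserts the tangle
\[
\tfrac13+\left(\tfrac23-1\right)=\tfrac13+\left(-\tfrac13\right).
\]
This is a two-strand tangle followed by its reflection, so there is a ribbon concordance to it from the trivial tangle.

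Make this insertion $N$ times in every band of $S$. Call the resulting surface $S^+$ and its boundary $J^+$. Now cut each of the original bands, away from the insertions. What remains of $S^+$ is a disk with legs, and its boundary $M$ is a connected sum of trefoils of both handednesses. The local concordances give ribbon concordances
\[
C_J\colon J\to J^+,\qquad C_M\colon U\to M.
\]
Restoring the cut bands gives a cobordism
\[
G\colon M\to J^+.
\]
Although $S^+$ is non-orientable, $G$ is oriented, because the inserted tangles join their endpoints as the trivial tangle does. It is connected and has the same genus as $S$.

\begin{prop}\label{prop:thread}
If $N$ is large and even, then $G$ is essential. Moreover, let $T$ be a cobordism from $J^+$ made of oriented bands along prescribed arcs, all with their feet on a short interval of the boundary of the disk. If these bands have sufficiently many negative full twists, then $H(T\circ G)\neq0$ in both theories.
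\end{prop}

\begin{proof}
Let $S^\circ$ be obtained from $S^+$ by replacing each leg $[3]$ with a leg $[2]$. It is obtained from $S$ by adding $N/2$ negative full twists to each band and plumbing positive Hopf bands. For large $N$ the twisted copy of $S$ is the ribbon of a Legendrian graph, and hence is strongly quasipositive \cite{BI}. So $S^\circ$ is strongly quasipositive as well \cite{Rud}.

Define $M^\circ$ and $G^\circ\colon M^\circ\to\partial S^\circ$ by cutting and restoring bands, as before. Removing a half twist from each leg $[3]$ gives a cobordism $R\colon M\to M^\circ$ made of saddles. Each saddle replaces a trefoil summand by a Hopf link. It is the second map of an additive triangle, with determinants $e$, $3e$ and $2e$ for some $e$. So $H(R)$ is surjective.

We may assume that the bands of $T$ miss these saddles. They then also define a cobordism $T^\circ$ from $\partial S^\circ$. It is oriented, since all the feet lie on one interval of the boundary of the disk. The pushed-in surface $S^\circ$ factors through $G^\circ$, so Lemma~\ref{lem:positive} gives $H(T^\circ\circ G^\circ)\neq0$. Hence $H(T^\circ\circ G^\circ\circ R)\neq0$. The saddles of $R$ are disjoint from all the other bands, so they can be performed last. This factors the composite through $T\circ G$. The first assertion is the case in which $T$ has no bands.
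\end{proof}

\begin{cor}\label{cor:chain}
For any knots $K,K'$ there is a finite sequence of essential cobordisms $K\to\cdots\to K'$.
\end{cor}

\begin{proof}
The mirror of a ribbon concordance is ribbon. So by \ref{H1} and \ref{H4}, a ribbon concordance and its reverse are both essential. For every knot $J$ we thus have essential cobordisms $U\to M\to J^+\to J$. Applying this to $-J$ and turning the cobordisms around gives a sequence from $J$ to $U$.
\end{proof}

\subsection{A stabilized partner}

\begin{prop}\label{prop:pair}
There are connected oriented cobordisms $V,V^\star$ between the same two knots such that $V$ is essential, $V^\star$ is stabilized, and the corresponding surfaces in $B^4$ are topologically isotopic rel boundary.
\end{prop}

\begin{proof}
Take $J=U$, and let $S$ be its standard Seifert surface of genus one. Proposition~\ref{prop:thread} gives an essential cobordism $G\colon M\to J^+$ of genus one. The composite
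\[
G^\star=C_J\circ S\circ\overline{C}_M\colon M\to U\to U\to J^+,
\]
where $\overline{C}_M$ is the reverse of $C_M$, also has genus one, and it is stabilized. The group of $G$ is generated by the image of the knot group of $M$. The group of $G^\star$ is generated by the images of the knot groups of $M$ and $J^+$. We first make both groups cyclic.

Each trefoil summand of $-M$ bounds a linear plumbing with two bands, both of framing $2$ or both of framing $-2$; here framings count half twists. Extend this plumbing by two more bands of framing $-2$. Each new band gives an additive triangle:
\[
\begin{array}{c|c|c}
\text{original framings}&\text{first new band}&\text{second new band}\\ \hline
-2,-2& 4=3+1& 5=4+1\\
2,2& 8=3+5& 13=8+5
\end{array}
\]
The result is a knot, and the induced map is injective. The first new band runs along a crossing arc of the standard trefoil diagram. It therefore identifies two distinct Wirtinger generators, and these generate the trefoil group. Do this for every summand and turn the cobordism around. We obtain an oriented cobordism $Q$ from some knot to $M$, such that $H(Q)$ is surjective and the knot group of $M$ maps onto the group of $Q$, which is cyclic.

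At the other end, choose generators of the knot group of $J^+$. For each generator attach a band that follows it, with both feet on the short interval of Proposition~\ref{prop:thread}. Then attach a second band with interlaced feet, so that the boundary is again a knot. Let $T$ be the resulting cobordism. Its bands make a meridian central, so the knot group of $J^+$ maps onto the group of $T$, which is cyclic. Twist the bands as required by Proposition~\ref{prop:thread}, and put
\[
V_0=T\circ G\circ Q,\qquad V_0^\star=T\circ G^\star\circ Q.
\]
Then $V_0$ is essential and $V_0^\star$ is stabilized. They have the same genus and, by van Kampen's theorem, cyclic groups. By \ref{T1} and \ref{T2}, the corresponding surfaces in $B^4$ satisfy
\[
V_0\#nT^2\cong V_0^\star\#nT^2
\]
smoothly rel boundary, for some $n\geq3$.

The untwisted positive Whitehead double of the right-handed trefoil has Alexander polynomial one and a strongly quasipositive Seifert surface of genus one \cite{Rud93}. Let $\Theta$ be the boundary sum of $n$ pushed-in copies of this surface. It is essential by Lemma~\ref{lem:positive}. By \ref{T3}, it is topologically isotopic rel boundary to $\Delta\#nT^2$ for a locally flat disk $\Delta$. So, topologically,
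\[
V_0\natural\Theta\;\cong\;(V_0\#nT^2)\natural\Delta\;\cong\;(V_0^\star\#nT^2)\natural\Delta\;\cong\;V_0^\star\natural\Theta .
\]
Take $V=V_0\natural\Theta$ and $V^\star=V_0^\star\natural\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cob}]
Write $V\colon K_0\to K_1$. By Corollary~\ref{cor:chain} there are essential cobordisms $E_i\colon K_i\to K_{i+1}$ for $1\leq i<m$, with $K_m=K_0$. The cobordism
\[
V\natural E_1\natural\cdots\natural E_{m-1}\colon K_0\#\cdots\#K_{m-1}\longrightarrow K_1\#\cdots\#K_m
\]
is essential, and its two ends are the same knot $L$. Let $E$ be its composite with an isotopy permuting the summands, and define $E^\star$ in the same way from $V^\star$. Let $\BB$ be the four-ball containing the summand $V$, with collars removed so that it lies in the interior.
\end{proof}

\section{Piping and branched covers}\label{sec:pipe}

\subsection{Piping}
A \emph{singular surface} is a closed oriented surface in $S^4$ that is smooth except at finitely many points, near which it is the cone on a link. The link of a smooth point is the unknot.

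Suppose two points $p^-$ and $p^+$ have links $-J$ and $J$. Join them by an arc $\gamma$ whose interior misses the surface. A regular neighborhood $N$ of $\gamma$ is a four-ball that meets the surface in two cones, with boundary the split link $-J\sqcup J$. Place $J$ in a three-ball. To \emph{pipe} along $\gamma$ is to replace $N$ by $(B^3,J)\times I$. The ambient manifold is again $S^4$. Piping two smooth points adds a tube. By van Kampen's theorem, the new group is obtained from the old one by identifying the two local groups along $\gamma$.

A \emph{cover} of a singular surface will mean an action of its group on a countable set of \emph{sheets}, such that every orbit of the local group at a point of the surface has at most two elements. We call these orbits \emph{local orbits}, and those with two elements \emph{ramified}. A local orbit at $p$ corresponds to a point over $p$ in the associated branched cover of $S^4$. The link of this point is either $S^3$ or a double cover of $S^3$ branched along a sublink. The \emph{total space} is the branched cover with its non-manifold points deleted.

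A cover extends over a pipe along $\gamma$ exactly when transport along $\gamma$ intertwines the actions of the two local groups. Each local orbit $O^-$ at $p^-$ is then matched with a local orbit $O^+$ at $p^+$. The piping can be performed upstairs on one matched pair at a time.

\begin{lem}\label{lem:cancel}
Suppose that for each of the lifts of $\gamma$ joining $O^-$ to $O^+$ there is a three-sphere in the total space that meets this lift transversely once. Suppose these spheres are disjoint, and that each misses the other lift if there are two. Then piping $O^-$ to $O^+$ has the following effect on the total space. Cut along the spheres and cap off with balls; then remove cone neighborhoods of the two points and identify their links.
\end{lem}

\begin{proof}
Let $n=|O^-|$, and let $Y$ be the common link of the two points. Before piping, the relevant component of the preimage of $N$ consists of two cones on $Y$ joined by $n$ one-handles. Afterwards it is $(Y\setminus n\text{ balls})\times I$. So piping amounts to removing the cones, identifying the two copies of $Y$, and doing surgery on the $n$ circles formed by the lifts of $\gamma$.

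A neighborhood of one of these circles together with its three-sphere is a punctured $S^1\times S^3$. Surgery on the circle, with either framing, turns this neighborhood into a ball. So does cutting along the sphere and capping off.
\end{proof}

\subsection{The switch}
Let $E$, $W$ and $\BB$ be as in Theorem~\ref{thm:close}. Let $L$ be the knot at the ends of $E$, and put $Y=\Sigma(L)$. Compact subsets of $Y\times\RR$ embed in a collar of $W$. Connected sums and open subsets of $W$-small manifolds are $W$-small.

Coning off the two ends of $E$ gives a singular surface with cone points $a^\pm$. The suspension of $L$ is a singular surface with cone points $b^\pm$. Let $Z_a$ be their connected sum, taken outside $\BB$. The total space of its double cover is
\begin{equation}\label{eq:Za}
\mathring{W}\,\#\,(Y\times\RR),
\end{equation}
where the ends over $a^\pm$ belong to the first summand and those over $b^\pm$ to the second.

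Choose an orientation-preserving diffeomorphism of $S^4$ that is the identity on $\BB$ and exchanges the cones at $a^\pm$ with those at $b^\pm$. Let $Z_b$ be the image of $Z_a$. The two surfaces agree on five balls, namely $\BB$ and the cone neighborhoods, and both are connected outside these balls. Apply \ref{T1} there. After an isotopy of $Z_b$, we find a single surface $Z$ that is obtained from $Z_a$ by adding tubes along disjoint arcs $\alpha_1,\dots,\alpha_r$, and also from $Z_b$ by adding tubes along disjoint arcs $\beta_1,\dots,\beta_r$.

Choose two disjoint small three-balls transverse to $\alpha_i$, each meeting $Z$ in a meridian circle of the tube. Let $A_i$ and $A_i'$ be their boundaries, in the order in which $\alpha_i$ meets the balls. Define $B_i$ and $B_i'$ from $\beta_i$ in the same way. We call these $4r$ two-spheres \emph{markers}, and orient them. They miss $Z$ and $\BB$. The $A$-markers are pairwise disjoint, as are the $B$-markers, and we perturb the two families to be transverse. Let
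\[
\cS=Z\cup\bigcup_i(A_i\cup A_i'\cup B_i\cup B_i').
\]
Surfaces in $S^4$ have intersection number zero. So the double points between any two markers can be matched in pairs of opposite sign. The links of the points in such a pair are mirror Hopf links, and we identify them so that each marker corresponds to itself. Together with $(a^-,a^+)$ and $(b^-,b^+)$, these pairs account for all singular points of $\cS$.

\begin{lem}\label{lem:pieces}
The singular surface $\cS$ has the following connected covers, all with $W$-small total spaces.
\begin{enumerate}[leftmargin=*]
\item The trivial one-sheeted cover.
\item For each marker $C$, a double cover $P_C$ ramified only along $C$.
\item A cover $P_a$, ramified along $Z$ and unramified along the $B$-markers. For each ramified point over $b^\pm$, its total space can be written as $(Y\times\RR)\#X'$ with $X'$ $W$-small, so that this point is an end of the first summand.
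\item A cover $P_b$ with the same properties, after exchanging $a$ with $b$ and $A$ with $B$.
\end{enumerate}
\end{lem}

\begin{proof}
Each marker is unknotted, so the first two kinds have total space $S^4$. By symmetry it remains to construct $P_a$. We ignore the $B$-markers, and begin with a cover of the disjoint union of $Z_a$ and the $A$-markers.

Let $\Phi$ be the free group on $s_1,\dots,s_r$. For each $h\in\Phi$ take a copy $X_h$ of the double cover \eqref{eq:Za}, and denote the two lifts of $\alpha_i$ in it by $\alpha_i^+$ and $\alpha_i^-$. For each triple $(h,i,\pm)$ take a copy $S_{h,i,\pm}$ of the trivial cover $S^4$. Slit $S_{h,i,\pm}$ along the small ball bounded by $A_i$, slit $X_h$ along the lift of this ball that meets $\alpha_i^\pm$, and cross-glue. Join $S_{h,i,\pm}$ to $X_{hs_i}$ in the same way along the ball bounded by $A_i'$. Each cross-gluing is a connected sum.

The two lifts of $\alpha_i$ that start at the ramified point of $X_h$ pass through $S_{h,i,+}$ and $S_{h,i,-}$, and both end at the ramified point of $X_{hs_i}$. All other lifts of $\alpha_i$ join unramified points. So the cover extends over the tubes, and this defines $P_a$.

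Unramified tubes do not change the total space. The connected sum sphere between $X_h$ and $S_{h,i,\pm}$ is crossed by just one ramified lift, and it is crossed once. By Lemma~\ref{lem:cancel}, the total space is the connected sum of the manifolds $X_h$ in the pattern of the Cayley tree of $\Phi$. The assertions now follow from \eqref{eq:Za}.
\end{proof}

\subsection{The closed surface}\label{sec:closed}
Choose three disjoint balls $D_0,D_1,D_2$ in $S^4$. Place $\cS$ and $\BB$ in $D_0$, and place a three-component unlink of two-spheres $\cU_i$ in $D_i$ for $i=1,2$. The group of $\cS\sqcup\cU_1\sqcup\cU_2$ is the free product of the three groups. Let
\[
\Delta_i=\ZZ/2*\ZZ/2*\ZZ/2
\]
be the quotient of the group of $\cU_i$ by the squares of the meridians.

We will pipe the following pairs of points $(p_j^-,p_j^+)$:
\begin{itemize}[leftmargin=*]
\item the pairs of singular points of $\cS$ chosen above;
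\item for each marker, a smooth point on it and a smooth point on $Z$;
\item for each of the six spheres of $\cU_1\sqcup\cU_2$, a point on it and a smooth point on $Z$.
\end{itemize}
All these points are distinct and lie outside $\BB$. For each pair choose $i(j)\in\{1,2\}$ so that $D_{i(j)}$ contains neither point.

The group $\Delta_i$ has transitive actions on finite sets in which each of the three generators has a fixed point and the Schreier graph has arbitrarily many independent cycles. The stabilizer of a point is the free product of one copy of $\ZZ/2$ for each loop of the graph and a free group with one generator for each independent cycle. We may therefore choose a subgroup $\Lambda_i\subset\Delta_i$ that is the free product of
\begin{itemize}[leftmargin=*]
\item three groups of order two, generated by a conjugate of each of the three meridians; and
\item infinite cyclic groups $\langle w_j\rangle$, one for each pair with $i(j)=i$.
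\end{itemize}

Choose base paths to all the points $p_j^\pm$, avoiding $\BB$. For the points on $\cU_i$, choose them so that the meridians there are the three chosen involutions. Let $\gamma_j$ be the arc that starts at $p_j^-$, follows its base path out of its ball, runs around $w_j$ inside $D_{i(j)}$, and then follows the base path to $p_j^+$. In dimension four these arcs can be made embedded and disjoint.

\begin{defn}\label{def:F}
Let $F\subset S^4$ be the result of piping $\cS\sqcup\cU_1\sqcup\cU_2$ along all the arcs $\gamma_j$.
\end{defn}

This surface is smooth, closed, connected and oriented, and it contains $(\BB,E\cap\BB)$. We may add one more tube to $Z$ and count it in both families $\alpha$ and $\beta$. Its four markers can be chosen disjoint from each other and from the old ones. This raises the genus of $F$ by exactly one, so every sufficiently large genus occurs.

\section{Exotic surfaces}\label{sec:exotic}

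\subsection{The cover}\label{sec:cover}
We construct the cover of $F$ from \emph{pieces} of three types. A piece of type $0$ is one of the covers in Lemma~\ref{lem:pieces}. A piece of type $i\in\{1,2\}$ is a cover of $\cU_i$, given by the action of $\Delta_i$ either on itself (a \emph{regular} piece) or on the cosets of one of the three chosen involutions. Its total space is a connected sum of copies of $S^4$ in the pattern of a tree, so it is $W$-small.

In a piece of type $i\in\{1,2\}$, consider the Schreier graph of $\Lambda_i$ with respect to its chosen generators. Point stabilizers have order at most two, so this graph is a forest, apart from loops labelled by involutions. We call the edges labelled by the elements $w_j$ \emph{rails}.

A \emph{stage} consists of a set of sheets, expressed as a union of finitely many pieces in which distinct pieces of the same type are disjoint, together with finitely many bridges. A \emph{bridge} for the $j$th pair consists of local orbits $O^-$ at $p_j^-$ and $O^+$ at $p_j^+$, such that $w_j$ is defined on $O^-$ and maps it equivariantly onto $O^+$. The rails from $O^-$ to $O^+$ are said to belong to the bridge. A sheet is \emph{used} if it lies in at least two pieces. All our stages will satisfy the following condition.
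\begin{equation}\label{eq:inv}
\parbox{0.85\linewidth}{In each $\Lambda_i$-orbit of each piece of type $i\in\{1,2\}$, the used sheets span a connected or empty subgraph. Every rail with both ends used belongs to a bridge.}
\end{equation}

A stage determines a four-manifold, as follows. Take the part of each piece of type $i$ that lies over $D_i$, and take one copy of $S^4\setminus(D_0\cup D_1\cup D_2)$ for each sheet. Glue these together, cap the remaining boundary spheres with balls, and perform the piping on each bridge. We begin with the stage that consists of the single piece $P_a$, and enlarge it by two operations.

\emph{Attaching a piece.} Given a sheet $x$ that lies in no piece of type $i$, add a new piece of type $i$ that shares only the sheet $x$ with the old stage. Use the trivial cover if $i=0$, and a regular piece otherwise. This changes the manifold by a connected sum with a $W$-small manifold. It preserves \eqref{eq:inv} in each of the following cases:
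\begin{itemize}[leftmargin=*]
\item $x$ is already used;
\item $x$ is an unused sheet of a piece of type $0$;
\item the $\Lambda_i$-orbit containing $x$ has no used sheets;
\item $x$ is joined to a used sheet by an edge labelled by an involution.
\end{itemize}
The last case holds because a vertex adjacent to a subtree of a forest is joined to it by only one edge.

\emph{Adding a bridge.} Fix a used sheet $x$ and one of the points $p_j^\pm$. The two signs are symmetric, so suppose the point is $p_j^-$. After attaching a piece at $x$ if necessary, the local orbit $O^-$ of $x$ at $p_j^-$ is defined. Suppose it is not yet part of a bridge for the $j$th pair. Attach a piece of type $i(j)$ at each sheet of $O^-$ that lacks one. This is allowed by the list above, and afterwards all sheets of $O^-$ are used.

By \eqref{eq:inv}, no sheet of $O^+=w_jO^-$ is used: otherwise a rail leaving $O^-$ would belong to a bridge, and that bridge would contain $O^-$. So these sheets lie only in pieces of type $i(j)$, which is not the type of the ball containing $p_j^+$. We are therefore free to add a new piece $P$ of the latter type, identifying one of its local orbits at $p_j^+$ with $O^+$. We choose $P$ so that the identification is equivariant:
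\begin{itemize}[leftmargin=*]
\item If $O^-$ is unramified, take the trivial cover when $p_j^+\in\cS$. When $p_j^+\in\cU_i$, take the coset piece in which the meridian at $p_j^+$ has a fixed point.
\item If $O^-$ is ramified and $p_j^+\in\cU_i$, take a regular piece.
\item If $O^-$ is ramified and $p_j^+$ is a smooth point of $Z$ or of a marker $C$, take $P_a$ or $P_C$ respectively.
\item If $O^-$ is ramified and lies at a double point, it is ramified along only one of the two markers there. Call that marker $C$ and take $P_C$.
\item If $O^-$ is ramified and the pair is $(a^-,a^+)$, take $P_b$. If the pair is $(b^-,b^+)$, take $P_a$.
\end{itemize}
Declare $(O^-,O^+)$ to be a bridge. Condition \eqref{eq:inv} persists. In the old pieces we have added leaves to subtrees, along rails that belong to the new bridge. If $P$ has type $1$ or $2$, its used sheets form a vertex or an edge labelled by an involution.

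\begin{lem}\label{lem:stage}
The manifold of every stage obtained in this way is $W$-small.
\end{lem}

\begin{proof}
Only the last step in adding a bridge needs checking. Before piping, $P$ is joined to the old manifold by one connected sum sphere for each sheet of $O^+$. Each lift of $\gamma_j$ from $O^-$ to $O^+$ enters $P$ through its own sphere, and crosses that sphere once. By Lemma~\ref{lem:cancel}, the new manifold is obtained from the disjoint union of the old manifold and the total space of $P$ by identifying the links of the two points.

If that link is $S^3$, this is a connected sum of $W$-small manifolds. Otherwise the link is $Y$, and we are in the last case of the list. By Lemma~\ref{lem:pieces}, the total space of $P$ is then $(Y\times\RR)\#X'$, and it is glued on along an end of the first summand. This only lengthens an end of the old manifold and forms a connected sum with $X'$.
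\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:close}]
Any sheet of a stage can be made used in finitely many operations. If it lies in a piece of type $0$, or in a $\Lambda_i$-orbit without used sheets, attach a piece at it. Otherwise join it to a used sheet by a path in the Schreier graph, and work along this path. Cross an edge labelled by an involution by attaching a piece, and cross a rail by adding its bridge. Once a sheet is used, we can attach pieces of all types at it, and put each of its local orbits in a bridge.

Each stage has countably many sheets. By a diagonal enumeration, there is a sequence of stages in whose union every sheet lies in a piece of each type, and every local orbit at each $p_j^\pm$ belongs to a bridge for the $j$th pair. The union is then a cover of $\cS\sqcup\cU_1\sqcup\cU_2$ that extends over all the pipes. It is therefore a cover of the surface $F$ of Definition~\ref{def:F}. It is ramified, since it contains $P_a$, and all meridians of $F$ are conjugate. So each meridian acts with order exactly two.

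Let $X$ be the total space. A compact subset of $X$ involves only finitely many sheets and bridges, so it embeds in the manifold of some stage. By Lemma~\ref{lem:stage}, $X$ is $W$-small.
\end{proof}

\subsection{Connected surfaces}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $E$, $E^\star$ and $\BB$ from Theorem~\ref{thm:cob}, and let $F$ and $X$ be given by Theorem~\ref{thm:close}. Obtain $F^\star$ from $F$ by replacing $E\cap\BB$ with $E^\star\cap\BB$. Then $F^\star$ is stabilized and is topologically isotopic to $F$.

Suppose that $F$ is stabilized, and let $B$ be a four-ball meeting it in a standard punctured torus. The group $\pi_1(B\setminus F)$ is generated by a meridian, which acts on the sheets of $X$ with order two. So some component of the preimage of $B$ is the double cover of $B$ branched along $B\cap F$. This is a punctured $S^2\times S^2$. Since $X$ is $W$-small, it embeds in $\#^kW$ for some $k$, which contradicts Lemma~\ref{lem:obstruct}(1).

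Being stabilized is preserved by all diffeomorphisms of $S^4$, so none carries $F$ to $F^\star$.
\end{proof}

\subsection{Surface links}
To use Khovanov homology, we leave $Z$ unramified and keep track of one component of its preimage.

\begin{proof}[Proof of Theorem~\ref{thm:links}]
Take $E$, $E^\star$ and $\BB$ from Theorem~\ref{thm:cob}. Let $\cL$ be obtained from $\cS\sqcup\cU_1$ by piping only the pairs of singular points, with $i(j)=1$ for every pair. This is a smooth oriented surface link. Let $F_0$ be the component coming from $Z$. By adding tubes as in \S\ref{sec:closed}, we may assume that $F_0$ has larger genus than every other component.

Define $\cL^\star$ by replacing $E\cap\BB$ with $E^\star\cap\BB$. It is topologically isotopic to $\cL$, and its component of largest genus is stabilized by a ball that misses the other components. It suffices to show that no such ball exists for $F_0$.

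Call a pair consisting of a four-manifold and a surface \emph{$E$-small} if each compact subset embeds, as a pair, in a connected sum of finitely many copies of $(I\times S^3,E)$. Lemma~\ref{lem:cancel} holds for such pairs, with the same proof, provided the three-spheres miss the surface. When the surface has a cone point, we delete that point from the total space.

Repeat the construction of $P_a$ in Lemma~\ref{lem:pieces}, with each $X_h$ a copy of the trivial cover $(S^4,Z_a)$, and with one intermediate copy of $S^4$ for each pair $(h,i)$. We get a cover $P_a'$ ramified only along the $A$-markers. The lift of $\alpha_i$ that starts in $X_h$ ends in $X_{hs_i}$. So the copies of $Z_a$ in the $X_h$ are joined into one component of the preimage of $Z$, which we call \emph{distinguished}. By Lemma~\ref{lem:cancel}, the resulting pair is a connected sum of copies of
\[
(\mathring I\times S^3,\mathring E)\,\#\,(\RR\times S^3,\RR\times L),
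\]
and its distinguished ends over $b^\pm$ lie in the product summands. Define $P_b'$ symmetrically.

Now run the construction of \S\ref{sec:cover} with pieces of types $0$ and $1$ only, starting from $P_a'$. When a bridge starts at a distinguished point over $a^\pm$, take the new piece to be $P_b'$, and attach it at a distinguished point. For a distinguished point over $b^\pm$, take $P_a'$. At a ramified double point take $P_C$, as before, and in all other cases take the trivial cover.

The proof of Lemma~\ref{lem:stage} applies to the distinguished surface. A bridge at a distinguished point lengthens one of its ends and forms a connected sum with an $E$-small pair. Every other operation forms a connected sum, away from the distinguished surface, with a manifold whose compact subsets embed in $S^4$. In the limit we obtain a branched cover $X$ of $\cL$, unramified along $F_0$, and a component $\widetilde F_0$ of the preimage of $F_0$ such that $(X,\widetilde F_0)$ is $E$-small.

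Suppose a ball meets $\cL$ in a standard punctured torus contained in $F_0$. The group of this torus in the ball is generated by a meridian of $F_0$, which acts trivially on the sheets. So the ball lifts to $X$, and some lift meets $\widetilde F_0$. It follows that a connected sum of copies of $(I\times S^3,E)$ is stabilized, which contradicts Lemma~\ref{lem:obstruct}(2).
\end{proof}

\subsection{Questions}
\begin{enumerate}[leftmargin=*,label=(q-\arabic*)]
\item How small can the genus in Theorem~\ref{thm:main} be? Our construction creates genus in the cobordism $E$, in the surface $Z$, and in the piping of double points. Is there an exotic pair of tori, or of spheres?
\item The cover $X$ exists because the group of $F$ is very large. Is there an exotic pair of oriented surfaces in $S^4$ with cyclic group?
\item Can Theorem~\ref{thm:main} be proved with Khovanov homology alone? For a connected surface, ramified copies of $E$ cannot be avoided in our construction, and so the total space no longer embeds locally in $S^4$.
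\item Is there an infinite family of pairwise exotic connected oriented surfaces in $S^4$? One approach would be to refine the condition $H(E)\neq0$ using the maps on the odd Khovanov homotopy type constructed in \cite{SSS}.
\end{enumerate}

\end{document}
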